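\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}
\setlist[itemize]{leftmargin=*}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\de}{\partial}
\newcommand{\media}{\mathop{-\hspace{-10.5pt}\int}\nolimits}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Imm}{Imm}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\id}{id}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
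\newtheorem{thm}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

\subjclass[2020]{49Q05, 49Q20, 58E12}
\keywords{Anisotropic minimal surfaces, min-max, multiplicity one, Morse index, atomic condition}

\begin{document}

\title[Multiplicity one for anisotropic min-max surfaces]{Multiplicity one for min-max anisotropic minimal surfaces in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pigati and Rivi\`ere proved that the area width of a $k$-dimensional family of immersed closed oriented surfaces is attained by a branched minimal immersion with multiplicity one and Morse index at most $k$. We extend this theorem to every smooth elliptic integrand, even or not, on a three-manifold and, in arbitrary codimension, to every integrand in a fixed $C^2$-neighborhood of the area. With a H\"older continuous conformal critical map in place of the branched immersion, it holds under an oriented form of the atomic condition.
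\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed connected oriented surface and $\M^m$ a closed Riemannian manifold, with $m\ge3$. The viscosity method of Rivi\`ere \cite{rivminmax} solves min-max problems for the area of immersions $\Sigma\to\M$ by penalizing the second fundamental form. Its output is a branched minimal immersion carrying a locally constant integer multiplicity $N_\infty$ \cite{pigriv}. In \cite{multone}, Pigati and Rivi\`ere showed that $N_\infty\equiv1$. Together with \cite{miche,rivlower}, this gave their min-max theorem: the width of a $k$-dimensional family is the area of a branched minimal immersion with genus at most that of $\Sigma$ and Morse index at most $k$.

These arguments rest on the monotonicity formula, which essentially characterizes the area among parametric functionals \cite{allard}. The approaches through harmonic maps \cite{sacks,cm,zhou} are also tied to the area. The purpose of this paper is to prove the min-max theorem of \cite{multone} for the \emph{anisotropic area}
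\[ \F(\Phi):=\int_\Sigma F(\Phi,\tau_\Phi)\,d\operatorname{vol}_{g_\Phi}. \]
Here $\tau_\Phi$ is the oriented tangent plane, $g_\Phi$ is the induced metric, and the \emph{integrand} $F$ is a smooth positive function on the bundle of oriented $2$-planes tangent to $\M$. We do not require $F$ to be even, i.e. independent of the orientation.

In codimension one there is by now an anisotropic Almgren--Pitts theory, due to De Philippis and De Rosa \cite{dd} and to De Philippis, De Rosa and Li \cite{ddl}. For one-parameter sweepouts, Jiao and Zou \cite{jz} obtained an index bound and generic multiplicity one. For even integrands on three-manifolds, De Rosa, Halavati and Wang \cite{dhw} developed the Simon--Smith variant, reaching full regularity and genus bounds under an ellipticity bound or a pinching condition. These works concern embedded hypersurfaces. In higher codimension, Hildebrandt and von der Mosel \cite{hm1,hm2} constructed conformally parametrized \emph{minimizers}, but we are not aware of a counterpart of \cite{multone}.

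\begin{definition}
An \emph{admissible family of dimension $k$} is a nonempty collection $\mathcal A$ of triples $(X,Y,\Phi)$, where $X$ is a compact metric space of covering dimension at most $k$, $Y\subset X$ is closed (possibly empty) and $\Phi:X\to\Imm(\Sigma,\M)$ is continuous. We require that $\mathcal A$ is stable under homotopies of $\Phi$ relative to $Y$, and that the \emph{width}
\[ W:=\inf_{\mathcal A}\max_{x\in X}\F(\Phi_x) \]
is positive and strictly larger than $\sup_{\mathcal A}\sup_{y\in Y}\F(\Phi_y)$.
\end{definition}

This covers the usual families given by homotopy and homology classes, with the usual nontriviality assumption (compare \cite{miche}).

A map from a Riemann surface to $\M$ is \emph{$F$-minimal} if it is continuous, of class $W^{1,2}_{loc}$, weakly conformal and critical for $\F$. Its \emph{regular set} $\reg(\Phi)$ is the largest open set where it is a smooth immersion. As in \cite{multone}, the Morse index is computed with variations compactly supported in this set.

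Our hypothesis (H) on the integrand, and its uniform version (UH), are stated in Definition \ref{hyp}. For even integrands, (H) follows from the \emph{atomic condition} of De Philippis, De Rosa and Ghiraldin \cite{ddg}, and (UH) from the \emph{uniform scalar atomic condition} of De Rosa and Tione \cite{dt}.

\begin{thm}\label{main}
Assume that $F$ satisfies {\upshape(H)} and let $\mathcal A$ be an admissible family of dimension $k$. There exist a closed, possibly disconnected Riemann surface $S$ and a H\"older continuous $F$-minimal map $\Phi:S\to\M$, nonconstant on each component, such that
\begin{enumerate}[label=\upshape(\roman*)]
\item the genera of the components of $S$ add up to at most $\operatorname{genus}(\Sigma)$;
\item $\F(\Phi)=W$;
\item $\operatorname{index}(\Phi)\le k$;
\item $\Phi$ is the limit, with multiplicity one, of a min-max sequence of immersions $\Phi_j$.
\end{enumerate}
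\end{thm}

The meaning of (iv) is as follows. Each $\Phi_j$ belongs to a member of $\mathcal A$ on which $\max\F\le W+o(1)$. There are a finite set $Z\subset S$ and embeddings $\psi_j$ into $\Sigma$ of an exhaustion of $S\setminus Z$ such that $\Phi_j\circ\psi_j\to\Phi$ locally uniformly and \emph{strongly} in $W^{1,2}_{loc}(S\setminus Z)$. Finally, the varifolds induced by $\Phi_j$ converge to the one induced by $\Phi$, with $N_\infty\equiv1$. As in \cite{multone}, this is multiplicity one on the domain: $\Phi$ may still cover its image several times.

\begin{thm}\label{regthm}
If $F$ satisfies {\upshape(UH)}, every $F$-minimal map $\Phi$ has $d\Phi=0$ a.e. outside $\reg(\Phi)$. Moreover, there is $\delta(m)>0$ such that {\upshape(H)} and {\upshape(UH)} hold in each of the following cases:
\begin{enumerate}[label=\upshape(\alph*)]
\item $m=3$ and $F$ is elliptic;
\item $m\ge3$ and $\|F(p,\cdot)-1\|_{C^2}\le\delta(m)$ for all $p\in\M$.
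\end{enumerate}
In these two cases, every nonconstant $F$-minimal map of a closed connected surface is a branched immersion. Namely, it is $C^1$, it is a smooth immersion outside finitely many zeros of $d\Phi$, and its second fundamental form is square integrable.
\end{thm}

\begin{corollary}\label{cor}
In cases {\upshape(a)} and {\upshape(b)}, the width of every admissible family of dimension $k$ is attained, with multiplicity one, by an $F$-minimal branched immersion with genus at most $\operatorname{genus}(\Sigma)$ and Morse index at most $k$.
\end{corollary}

For $F\equiv1$, an $F$-minimal map is continuous and weakly harmonic, hence smooth, and Corollary \ref{cor} is the min-max theorem of \cite{multone}. Note that $\delta(m)$ depends neither on $\M$, $\Sigma$, $\mathcal A$, nor on the derivatives of $F$ with respect to $p$.

Our proof is independent of \cite{rivminmax,pigriv,multone}. It uses a different relaxation, and we make no claim about the critical points obtained by penalizing $\F$ with the second fundamental form. By convex integration, the width does not change if immersions are deformed through arbitrary maps. We can then freeze the conformal structures along a nearly optimal family and work with a first order functional. Near conformal maps, this is $\F$ plus \emph{small} multiples of the conformal defect and of $\int|du|^4$. Struwe's monotonicity trick shows that the defect vanishes in the limit. Since its coefficient also tends to zero, the limiting second variation is that of $\F$, although we never vary the conformal structure. Multiplicity one comes from compensated compactness, with no iteration over scales.

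Sections \ref{backsec} and \ref{famsec} construct the approximating sequence. Section \ref{coresec} contains the compactness lemmas, Section \ref{multsec} the proof of Theorem \ref{main}, and Section \ref{regsec} the proof of Theorem \ref{regthm}.

One would like Theorem \ref{main} for all elliptic integrands in every dimension. We obtain this only for $m=3$. In the appendix we show that, for $m=8$, strong convergence can fail for an elliptic integrand, even along smooth $F$-minimal tori. We do not know whether the width is attained for such integrands. The appendix also shows that the bound $k\le\operatorname{index}(\Phi)+\operatorname{nullity}(\Phi)$, proposed in \cite{multone} as a companion to (iii), is false for general homological families of immersions, already for the area.

\section{Notation}

\begin{itemize}
\item We embed $\M$ isometrically in $\R^q$. The nearest point projection onto $\M$ is $\Pi$, and $\Pi_p$ is the orthogonal projection onto $T_p\M$. Discs in $\C=\R^2$ are written $B_r(z)$, or $B_r$ if $z=0$. Unless otherwise specified, constants $c,C>0$ depend only on $\M$ and $F$.
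\item Oriented planes in $T_p\M$ are identified with unit simple $2$-vectors $\tau$ and form the manifold $\Gr_p$. We extend $F(p,\cdot)$ to simple $2$-vectors by positive $1$-homogeneity. It is \emph{elliptic} if it extends to a positively $1$-homogeneous function on $\Lambda_2T_p\M$, smooth and positive away from $0$, whose Hessian at each $\tau\ne0$ is positive definite on $\tau^\perp$.
\item For a linear map $P:\R^2\to T_p\M$ with columns $P_1,P_2$, we set $f(p,P):=F(p,P_1\wedge P_2)$. Thus $\F(u)=\int f(u,\nabla u)$ makes sense, and is continuous, on $C^0\cap W^{1,2}$. Variations of $u$ are always taken in the form $\Pi(u+tw)$, with $w$ valued in $\R^q$.
\item $\cone_p$ is the cone of conformal linear maps $\R^2\to T_p\M$, including $0$. For a $2$-plane $E\subset T_p\M$, the subset $\cone_E$ consists of those with values in $E$, with either orientation.
\item For an immersion, $A$ is the second fundamental form in $\R^q$ and $K$ the Gaussian curvature.
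\end{itemize}

\section{Background on parametric integrands}\label{backsec}

For $P$ injective we define the \emph{stress} $T(p,P):\R^q\to\R^2$ by
\[ \tr(T(p,P)H)=D_Pf(p,P)[\Pi_pH]\qquad\text{for all }H:\R^2\to\R^q, \]
and we let $T(p,0):=0$. We often omit $p$. Since $f(PL)=f(P)\det L$ for $L\in GL^+(2)$, we have $T(P)P=f(P)\id$ and
\[ P\,T(P)=|P_1\wedge P_2|\,\B(\tau), \]
where $\B(\tau)=\B(p,\tau)\in\operatorname{End}(\R^q)$ depends only on the oriented plane $\tau$ of $P$. It is $F(\tau)$ times a projection onto that plane, so $\tr\B=2F$. For conformal $P$ we get $T(P)=P^*\B(\tau)$. In particular, if $E$ is oriented by $\tau_E$, then
\begin{equation}\label{planar}
T(P)|_E=F_{ev}P^*+F_{odd}\adj P\qquad\text{for all }P\in\cone_E,
\end{equation}
where $F_{ev}:=\frac12(F(\tau_E)+F(-\tau_E))$ and $F_{odd}:=\frac12(F(\tau_E)-F(-\tau_E))$. The right-hand side is \emph{linear} in $P$.

In a conformal chart, an $F$-minimal map satisfies
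\begin{equation}\label{el}
\int\tr(T(u,\nabla u)\nabla w)+b(u,\nabla u)\cdot w=0
\end{equation}
for all compactly supported $w\in L^\infty\cap W^{1,2}$, where $b$ is continuous and $|b(p,P)|\le C|P|^2$. A \emph{frozen solution} at $p$ is a map $v\in C^0\cap W^{1,2}_{loc}$ into $T_p\M$ with $\nabla v\in\cone_p$ a.e. and $\operatorname{div}T(p,\nabla v)=0$. It is $F$-minimal for a translation invariant integrand on a flat torus, so all local results below apply to it. By \eqref{planar}, a frozen solution with values in a plane is harmonic.

\begin{definition}\label{hyp}
We consider the following conditions, for all $p\in\M$ and all $2$-planes $E\subset T_p\M$.
\begin{itemize}[leftmargin=35pt]
\item[(H)] If $\mu$ is a finite positive measure on $\Gr_p$ such that $\int\tau\,d\mu\in\Lambda_2E$ and $\int\B\,d\mu$ has image in $E$, then $\mu$ is concentrated on $\{\pm\tau_E\}$.
\item[(UH)] There are $\Lambda\in\operatorname{End}(\R^q)$ and a constant $2$-form $\omega$, of norm at most $1$ and both vanishing on $E$, such that
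\[ \tr(\Lambda\B(\tau))+\omega(\tau)\ge c\dist(\tau,\Lambda_2E)^2\qquad\text{for all }\tau\in\Gr_p, \]
with $c>0$ independent of $p$ and $E$.
\end{itemize}
\end{definition}

Integrating against $\mu$, we see that (UH) implies (H). For even $F$, the atomic condition of \cite{ddg} says that $\int\B\,d\mu$ has rank at most two only if $\mu$ charges at most one unoriented plane, which gives (H). The condition of \cite{dt} is (UH) with $\omega=0$ and $\Lambda$ proportional to $F(\tau_E)\id-\B(\tau_E)$.

\begin{lemma}[two classes of integrands]\label{classes}
In cases {\upshape(a)} and {\upshape(b)} of Theorem \ref{regthm}, condition {\upshape(UH)} holds and every smooth $F$-minimal immersion satisfies
\begin{equation}\label{saddle}
K\le-c|A|^2+C,
\end{equation}
with $C=0$ for frozen solutions. In case {\upshape(b)} we also have
\begin{equation}\label{monotone}
\tr\big((T(P)-T(P'))(P-P')\big)\ge\tfrac12|P-P'|^2\qquad\text{for }P,P'\in\cone_p.
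\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{classes}]
(a) Identify oriented planes with unit normals $n$ and let $\xi(n):=\nabla F(n)$. Then $\B(n)=F(n)\id-\xi(n)\otimes n$ on $T_p\M$, and ellipticity gives $F(n')-\xi(n)\cdot n'\ge c|n-n'|^2$ for unit vectors. Let $E=e^\perp$ with $|e|=1$, $F_\pm:=F(\pm e)$ and $\xi_\pm:=\xi(\pm e)$. We take
\begin{equation}\label{choice}
\Lambda:=(\xi_+-\xi_-)\otimes e,\qquad\omega(n):=-(F_-\xi_++F_+\xi_-)\cdot n.
\end{equation}
Both vanish on $E$, since $\xi_\pm\cdot e=\pm F_\pm$. Expanding the products, one checks that
\[ \tr(\Lambda\B(n))+\omega(n)=(F(n)-\xi_+\cdot n)(F_-+\xi(n)\cdot e)+(F(n)-\xi_-\cdot n)(F_+-\xi(n)\cdot e). \]
This is at least $c|n-e|^2|n+e|^2=4c\dist(n,\R e)^2$, and (UH) follows after normalization. The Euler--Lagrange equation says that the trace of $D^2F(n)$ times the shape operator in $\M$ is bounded, and zero in the frozen case. With the Gauss equation this gives \eqref{saddle}, as is well known (see \cite{white}).

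(b) Let $\B_0(\tau)$ be the orthogonal projection onto $\tau$. Then $\Theta:=\B-\B_0$ satisfies $\Theta=\B_0\Theta$ and $\|\Theta\|_{C^1}\le C(m)\delta$. For $\Lambda_0:=\id-\B_0(\tau_E)$ we have $\tr(\Lambda_0\B_0(\tau))\ge\dist(\tau,\Lambda_2E)^2$. Write the planes near $\pm\tau_E$ as graphs of linear maps $H:E\to E^\perp$. Since $\Lambda_0\B_0$ is smooth and vanishes at $\pm\tau_E$, the error $\tr(\Lambda_0\B_0\Theta)$ equals $\ell_\pm(H)+O(\delta|H|^2)$ there, with linear forms $\ell_\pm=O(\delta)$. Elsewhere it is $O(\delta)$.

Now, for $\Lambda_1:E^\perp\to E$ (extended by zero on $E$) and $\omega\in E^*\wedge(E^\perp)^*$, the linear parts of $\tr(\Lambda_1\B(\tau))+\omega(\tau)$ at $\pm\tau_E$ are $F(\pm\tau_E)\tr(\Lambda_1H)\pm\ell(H)$, where the linear form $\ell$ can be prescribed through $\omega$. So we can cancel both $\ell_+$ and $\ell_-$ with $\Lambda_1,\omega=O(\delta)$. For small $\delta$ this gives (UH), with $\Lambda:=\Lambda_0+\Lambda_1$.

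The Euler--Lagrange equation gives $|\tr A|\le C(m)\delta|A|+C$, whence \eqref{saddle}. Finally, $T(P)-P^*=P^*\Theta(\tau)$ is $C(m)\delta$-Lipschitz on $\cone_p$, whence \eqref{monotone}.
\end{proof}

We now introduce the relaxation. It combines a dominance function, in the spirit of \cite{hm1,hm2}, with a subcritical term, in the spirit of \cite{sacks}. The \emph{conformal defect}
\[ D(P):=\frac{(|P_1|^2-|P_2|^2)^2+4(P_1\cdot P_2)^2}{|P|^2},\qquad D(0):=0, \]
vanishes on $\cone_p$ and satisfies $\dist(P,\cone_p)^2\le D(P)\le|P|^2$, with equality on the right exactly when $P$ is not injective. Fix a smooth $\chi_0:[0,1]\to[0,1]$, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,1]$, and let
\[ G(p,P):=\chi f(p,P)+(1-\chi)(\max F)|P|^2,\qquad\chi:=\chi_0(D(P)/|P|^2). \]
Then $G\ge f$, $G\ge c|P|^2$, and $G=f$ near $\cone_p\setminus\{0\}$. Both $G$ and $D$ are $SO(2)$-invariant, $2$-homogeneous and smooth for $P\ne0$, hence locally $C^{1,1}$.

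Given a metric $g$ on $\Sigma$ of area one and $\kappa,\epsilon\in(0,1)$, we set
\[ \E(u):=\int_\Sigma\big(G(u,du)+\kappa D(du)+\epsilon|du|^4\big)\,d\operatorname{vol}_g,\qquad u\in W^{1,4}(\Sigma,\M). \]
For maps into a fixed tubular neighborhood of $\M$ we let $\E(u):=\E(\Pi\circ u)$. Then $d\E$ is Lipschitz on bounded convex sets of such maps. We say that $u\in W^{1,4}(\Sigma,\M)$ is \emph{almost critical} if
\[ |d\E(u)[w]|\le\epsilon\|w\|\quad\text{for all }w,\qquad\text{where }\|w\|:=\|w\|_{L^\infty}+\|dw\|_{L^2}+\epsilon^{1/4}\|dw\|_{L^4}. \]

In a conformal chart, write $g=e^{2\lambda}|dz|^2$ and $a:=\epsilon e^{-2\lambda}$. The measures
\[ \nu:=(|\nabla u|^2+a|\nabla u|^4)\,dz,\qquad\beta:=(D(\nabla u)+a|\nabla u|^4)\,dz \]
do not depend on the chart. Let $P(z)$ be a measurable choice of a point of $\cone_{u(z)}$ closest to $\nabla u(z)$. We have $d\E(u)[w]=\int\tr(\mathcal T\nabla w)+\mathfrak b\cdot w$ where, by homogeneity and the $C^{1,1}$ bounds,
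\begin{equation}\label{structure}
\begin{gathered}
\tr(\mathcal T\nabla u)\ge c(|\nabla u|^2+a|\nabla u|^4),\qquad
|\mathcal T-T(u,P)|\le C(D^{1/2}+a|\nabla u|^3),\\
|\mathfrak b-b(u,P)|\le C(D^{1/2}|\nabla u|+a|\nabla u|^4).
\end{gathered}
\end{equation}

A conformal unit disc in $\Sigma$ is \emph{tame} if $|\nabla\lambda|\le\Gamma$ on it, where $\Gamma$ is a universal constant fixed in Section \ref{multsec}. On a tame disc $\sup a\le C\inf a$, and $a\ge c\epsilon$ since $g$ has area one.

\section{Two lemmas on families of maps}\label{famsec}

The first lemma is Gromov's convex integration \cite{gromov}, run with loops which are small in $L^2$.

\begin{lemma}[approximation by regular homotopies]\label{hprinc}
Let $X$ be a compact metric space, $Y\subset X$ closed, and let $\Phi:X\to\Imm(\Sigma,\M)$ and $u:X\times[0,1]\to W^{1,4}(\Sigma,\M)$ be continuous. Assume that $u_{x,t}=\Phi_x$ on $Y':=(X\times\{0\})\cup(Y\times[0,1])$. Then $u$ can be approximated in $C^0\cap W^{1,2}$, uniformly in $(x,t)$, by continuous maps $X\times[0,1]\to\Imm(\Sigma,\M)$ which agree with $u$ on $Y'$.
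\end{lemma}

\begin{proof}[Proof of Lemma \ref{hprinc}]
Mollifying $u_{x,t}-\Phi_x$ and projecting, we can assume that $u$ is continuous into $C^\infty(\Sigma,\M)$. For large $n$, the map
\[ \phi_{x,t}:=\Pi_{u_{x,t}}\Pi_{u_{x,(n-1)t/n}}\cdots\Pi_{u_{x,t/n}}\,d\Phi_x \]
is everywhere injective, and it equals $du$ over $Y'$. By a partition of unity, $\phi-du$ is a finite sum $\sum_ih_i\,d\xi_i$. Here each $\xi_i$ is a coordinate function of a chart of $\Sigma$, and $h_i$ is a continuous $\R^q$-valued function on $\Omega:=X\times[0,1]\times\Sigma$ with compact support over that chart. Thus
\begin{equation}\label{formal}
du+\Pi_u\sum_ih_i\,d\xi_i\quad\text{is injective at every point of }\Omega.
\end{equation}
After a small change we can assume that the supports of the $h_i$ avoid $Y'\times\Sigma$. It suffices to remove one term $h\,d\xi$ while preserving \eqref{formal}, by a small change of $u$ away from $Y'$.

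For $y\in\Omega$ over the chart, let $O_y$ be the set of vectors which can replace $h(y)$ in \eqref{formal}. It is the complement in $\R^q$ of an affine subspace of codimension $m-1\ge2$, so it is open, dense and connected. Fix $\eta>0$. We can cover $\supp h$ by finitely many small open sets $U_l$, with closures over the chart and disjoint from $Y'\times\Sigma$, having the following property. There are a vector $c_l$ with $|c_l|<\eta$ and paths $\sigma_l(y,\cdot):[0,1]\to O_y$, continuous in $y\in\overline U_l$, with values $h(y),c_l,-c_l$ at $0,\frac12,1$. Let $\rho_0,\rho_l$ be a partition of unity subordinate to the sets $\Omega\setminus\supp h$, $U_l$, and let $\chi_l\in C_c(U_l,[0,1])$ equal $1$ on $\supp\rho_l$.

Given a small $\theta>0$, we define a loop $\gamma(y,\cdot)$ of period $1$. It first rests at $h(y)$ for a time $(1-\theta)\rho_0(y)$. Then, for each $l$, it runs along $\sigma_l(y,\cdot)|_{[0,\chi_l(y)]}$ and back, resting for a time $(1-\theta)\rho_l(y)/2$ at each of the parameters $\chi_l(y)/2$ and $\chi_l(y)$. The remaining time $\theta$ is divided equally among these round trips, which are constant when $\chi_l(y)=0$. The map $\gamma$ is continuous and vanishes for $y\notin\bigcup_l\supp\chi_l$, and
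\[ \int_0^1\gamma(y,s)\,ds=O(\theta),\qquad\int_0^1|\gamma(y,s)|^2\,ds\le\eta^2+O(\theta). \]
For $y\in\bigcup_l\overline U_l$, the pairs $(y,\gamma(y,s))$ lie in a compact subset of $\{(y,c):c\in O_y\}$ independent of $\theta$. So for small $\theta$ we can smooth $\gamma$ along $\Sigma$ and in $s$, and subtract its mean, keeping $\gamma(y,s)\in O_y$ and $\int_0^1|\gamma|^2\le2\eta^2$. Finally let
\[ u':=\Pi\Big(u+\frac1n\int_0^{n\xi}\gamma(y,s)\,ds\Big),\quad\text{so that}\quad du'=du+\Pi_u\gamma(y,n\xi)\,d\xi+O(1/n). \]
For large $n$, \eqref{formal} holds for $u'$ without the term $h\,d\xi$, and $u'$ is $C\eta$-close to $u$ in $C^0\cap W^{1,2}$.
\end{proof}

The second lemma is a variant of the deformation argument of Fang and Ghoussoub \cite{fg}.

\begin{lemma}[lowering a $k$-dimensional family]\label{deform}
Let $X$ be a compact metric space of dimension at most $k$, with disjoint closed subsets $X_0,Y$, and let $0<\rho<1$. Let $\E_x$ be $C^1$ functions on the ball of radius $3\rho$ in a Banach space, depending continuously on $x\in X$ in the uniform norm. Assume that for each $x\in X_0$ one of the following holds:
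\begin{itemize}
\item there is $w$ with $\|w\|\le1$ and $d\E_x(v)[w]\le-\rho$ whenever $\|v\|\le\rho$;
\item there is a linear map $\xi\mapsto w_\xi$ on $\R^{k+1}$, with $\|w_\xi\|\le|\xi|$, such that
\[ \E_x(v+w_\xi)\le\E_x(v)+d\E_x(v)[w_\xi]-\rho|\xi|^2\qquad\text{whenever }\|v\|,|\xi|\le\rho. \]
\end{itemize}
Then for every $\eta>0$ there is a continuous map $x\mapsto v_x$, vanishing on $Y$, with $\|v_x\|\le\rho$ and
\[ \E_x(v_x)\le\E_x(0)+\eta-\rho^3(k+2)^{-2}\,\mathbf 1_{X_0}(x). \]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{deform}]
Let $s:=\rho/(k+2)$ and $\eta':=\eta/(3k+3)$. Since $\dim X\le k$, we can cover $X_0$ by $k+1$ finite collections of pairwise disjoint open sets $U\subset X\setminus Y$, so small that $|\E_x-\E_{x_U}|\le\eta'$ for $x\in U$, with a suitable $x_U\in X_0$. Choose $\chi_U\in C_c(U,[0,1])$ such that the sets $\{\chi_U=1\}$ cover $X_0$.

Starting from $v_x=0$, we modify $v_x$ in $k+1$ steps, one for each collection. If the first alternative holds at $x_U$, we add $s\chi_U(x)w$. Otherwise, we recall that a continuous map $X\to\R^{k+1}$ is a uniform limit of nowhere vanishing ones. Hence there is a continuous unit vector $n(x)$ with $d\E_{x_U}(v_x)[w_{n(x)}]\le\eta'$, and we add $s\chi_U(x)w_{n(x)}$. In both cases $v_x$ moves by at most $s$, and $\E_x(v_x)$ increases by at most $3\eta'-\rho s^2\chi_U(x)^2$. Summing over the steps gives the claim.
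\end{proof}

We combine the two lemmas with Struwe's monotonicity trick \cite{struwe}.

\begin{prop}[the approximating sequence]\label{sequence}
Let $\mathcal A$ be admissible of dimension $k$. There are metrics $g_j$ of constant curvature and area one, numbers $\kappa_j,\epsilon_j\to0$ and maps $u_j$ such that
\begin{enumerate}[label=\upshape(\arabic*)]
\item $\E_j(u_j)\to W$ and $\beta_j(\Sigma)\to0$;
\item $u_j$ is almost critical for $\E_j$;
\item for every linear map $\xi\mapsto w_\xi$ on $\R^{k+1}$ with $\|w_\xi\|_j\le|\xi|$, there are $v$ and $\xi$ with $\|v\|_j,|\xi|\le\epsilon_j$ and
\[ \E_j(u_j+v+w_\xi)-\E_j(u_j+v)-d\E_j(u_j+v)[w_\xi]>-\epsilon_j|\xi|^2; \]
\item there are immersions $\Phi_j$, in members of $\mathcal A$ on which $\max\F\le W+o(1)$, such that $\|\Phi_j-u_j\|_{L^\infty}+\|d\Phi_j-du_j\|_{L^2(g_j)}\to0$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Proposition \ref{sequence}]
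Fix a large $j$ and $(X,Y,\Phi)\in\mathcal A$ with $\max\F(\Phi_x)\le W+j^{-2}$. Let $g_x$ be the metric of constant curvature and area one which makes $\Phi_x$ conformal. It depends continuously on $x$ \cite{ee}, provided that on the sphere we normalize the uniformizing map at three points. Choose $\sigma\in(0,1)$ so that
\[ R_x(u):=\int_\Sigma(D(du)+\sigma|du|^4)\,d\operatorname{vol}_{g_x} \]
satisfies $R_x(\Phi_x)\le j^{-2}$ for all $x$. Let $\E_x^\kappa$ be the functional with data $(g_x,\kappa,\kappa\sigma)$, namely $\int G+\kappa R_x$. Define $W(\kappa):=\inf\max_x\E_x^\kappa(u_x)$, the infimum being taken over the maps $u:X\to W^{1,4}(\Sigma,\M)$ homotopic to $\Phi$ relative to $Y$.

By Lemma \ref{hprinc} and $G\ge f$, we have $W\le W(\kappa)\le W+2j^{-2}$ for $\kappa<1$. As $W(\cdot)$ is nondecreasing, there is $\kappa\in(0,1/j)$ where its derivative exists and is less than $3/j$. For all small $h>0$ we can then find a competitor with
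\[ \max_x\E_x^{\kappa+h}(u_x)\le W(\kappa)+4h/j. \]
The set $X_0:=\{x:\E_x^\kappa(u_x)\ge W(\kappa)-h/j\}$ is disjoint from $Y$ for large $j$, and on it $R_x(u_x)\le5/j$.

Suppose that, for each $x\in X_0$, (2) or (3) fails for $u_x$ and $\E_x^\kappa$. The maps $u_x$ are bounded in $W^{1,4}$ independently of $h$, and the norms $\|\cdot\|$ associated with $(g_x,\kappa\sigma)$ are uniformly equivalent to a fixed $W^{1,4}$ norm. Since $d\E_x^\kappa$ is Lipschitz on bounded sets, Lemma \ref{deform} applies to $\E_x^\kappa(u_x+\cdot)$ with $\rho$ \emph{independent of $h$}. Take $\eta:=h/(2j)$ and $h$ small. The competitor $\Pi(u_x+v_x)$ then has maximal energy less than $W(\kappa)$, a contradiction.

Hence some $u_j:=u_x$ with $x\in X_0$ satisfies (2) and (3), for $g_j:=g_x$, $\kappa_j:=\kappa$, $\epsilon_j:=\kappa\sigma$. Property (1) follows from the definition of $X_0$ and from $\beta_j(\Sigma)\le R_x(u_x)$. Property (4) follows from Lemma \ref{hprinc}.
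\end{proof}

\section{Technical compactness lemmas}\label{coresec}

\subsection{Informal discussion of the results}
Area could be lost in three ways in the limit. It could escape into thin filaments over a disc of small energy. Lemma \ref{holder} excludes this for any integrand, because our maps are continuous to begin with. It could be hidden in oscillations or in several sheets over the same part of the domain, which is the multiplicity problem. In Lemma \ref{strong}, weak continuity forces the averages of $\tau$ and $\B(\tau)$ to be tangent to the limit, and (H) reduces the problem to the linear identity \eqref{planar}. Finally, area could remain in long necks. There the average of $\tau$ vanishes and that of $\B(\tau)$ has rank at most one, which (H) also forbids; this is Lemma \ref{neck}.

\subsection{Rigorous statements and proofs}
We assume (H) throughout. Lemmas \ref{holder} and \ref{neck} also hold for $F$-minimal maps, with $\epsilon=0$, $a=0$, $\beta=0$ and the same proofs.

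\begin{lemma}[small energy gives a H\"older bound]\label{holder}
There are $\eta_0,\alpha>0$ with the following property. If $u$ is almost critical and $B_1$ is a tame disc with $\nu(B_1)+\epsilon\le\eta_0$, then
\[ [u]_{C^{0,\alpha}(B_{1/2})}\le C(\nu(B_1)^{1/2}+\epsilon^{1/8}). \]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{holder}]
Suppose first that $\osc_{B_R(z)}u\le\delta_0$ on a disc $B_R(z)\subset B_1$. For $B_{2r}(z')\subset B_R(z)$, we test with $w:=\chi(u-\bar u)$, where $\chi$ is a cutoff between $B_r(z')$ and $B_{2r}(z')$ and $\bar u$ is the mean on the annulus. Poincar\'e's inequality in $L^2$ and $L^4$ gives $\|w\|\le C$. For a fixed small $\delta_0$ the term with $\mathfrak b$ is absorbed, and \eqref{structure} gives
\[ \nu(B_r(z'))\le C\nu(B_{2r}(z')\setminus B_r(z'))+C\epsilon. \]
We fill the hole and iterate. On the other hand, $\int_{B_r(z')}|\nabla u|^2\le Cr\epsilon^{-1/2}$ by H\"older's inequality, since $a\ge c\epsilon$. Hence, for some $\alpha\le\frac14$ and all $z'\in B_{3R/4}(z)$, $r\le R/4$,
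\[ \int_{B_r(z')}|\nabla u|^2\le C\Big(\frac rR\Big)^{2\alpha}\nu(B_1)+C\min\{\epsilon,r\epsilon^{-1/2}\}\le C\Big(\frac rR\Big)^{2\alpha}(\nu(B_1)+\epsilon^{1/4}). \]
Morrey's lemma then gives
\begin{equation}\label{morrey}
R^\alpha[u]_{C^{0,\alpha}(B_{R/2}(z))}\le C(\nu(B_1)^{1/2}+\epsilon^{1/8}).
\end{equation}

Let $\theta\le\frac12$ be the largest number such that $u$ has oscillation at most $\delta_0$ on $B_{\theta(1-|z|)}(z)$ for all $z\in B_1$. By uniform continuity, $\theta>0$. If $\theta\le\frac14$, each disc $B_{2\theta(1-|z|)}(z)$ is covered by a bounded number of discs to which \eqref{morrey} applies. So the oscillation on it is at most $C\eta_0^{1/8}\le\delta_0$, contradicting maximality. Thus $\theta>\frac14$, and \eqref{morrey} gives the statement.
\end{proof}

The next lemma is a div-curl argument of Murat--Tartar type. De Rosa and Tione \cite{dt} used the atomic condition in a related way to exclude oscillations of stationary Lipschitz graphs.

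\begin{lemma}[strong convergence]\label{strong}
Let $p_j:B_1\to\M$ and $v_j:B_1\to\R^q$ be continuous maps converging uniformly to $p$ and $v$, with $v_j$ bounded in $W^{1,2}$. Let $P_j(z)\in\cone_{p_j(z)}$ satisfy $\|P_j-\nabla v_j\|_{L^2}\to0$, and set $T_j:=T(p_j,P_j)$. Assume that, for all $\chi\in C_c^\infty(B_1,\operatorname{End}(\R^q))$ and all smooth $\tilde v$,
\begin{equation}\label{divcurl}
\limsup_{j\to\infty}\Big|\int\tr\big(T_j\nabla(\chi(v_j-\tilde v))\big)\Big|\le C_\chi\|v-\tilde v\|_{L^\infty(\supp\chi)}.
\end{equation}
Then $v_j\to v$ in $W^{1,2}_{loc}(B_1)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{strong}]
Let $\mu_j$ be the image of $\frac12|P_j|^2dz$ under $z\mapsto(z,\tau_j(z))$, where $\tau_j$ is the oriented plane of $P_j$. Up to subsequences, $\mu_j\rightharpoonup\mu$ as Radon measures, $T_j\rightharpoonup\overline T$ in $L^2$, and $P_j$ generates a Young measure $(\gamma_z)$. Letting $\tilde v\to v$ locally in $C^0\cap W^{1,2}$ in \eqref{divcurl}, we get $P_jT_j\to\nabla v\,\overline T$ as distributions. Since $\tr\B=2F>0$, the projection of $\mu$ on $B_1$ is absolutely continuous, and we write $\mu=\mu_z\,dz$. Using also the weak continuity of Jacobians, for a.e. $z$ we have
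\begin{equation}\label{averages}
\int\B(p(z),\tau)\,d\mu_z=\nabla v\,\overline T,\qquad\int\tau\,d\mu_z=\de_1v\wedge\de_2v.
\end{equation}
Let $E\subset T_{p(z)}\M$ be a plane containing the image of $\nabla v(z)$. By (H), $\mu_z=m_+\delta_{\tau_E}+m_-\delta_{-\tau_E}$ for some $m_\pm\ge0$.

By lower semicontinuity, the image of $\frac12|P|^2\gamma_z$ in the Grassmannian is at most $\mu_z$. So $\gamma_z$ is concentrated on $\cone_E$. As $T$ has linear growth, $\overline T=\int T\,d\gamma_z$, and \eqref{planar} gives $\overline T|_E=F_{ev}(\nabla v)^*+F_{odd}\adj\nabla v$. The trace of the first identity in \eqref{averages} now reads
\[ 2F_{ev}(m_++m_-)+2F_{odd}(m_+-m_-)=F_{ev}|\nabla v|^2+2F_{odd}\det\nabla v, \]
while the second identity reads $m_+-m_-=\det\nabla v$. Hence $m_++m_-=\frac12|\nabla v|^2$. This means that $|\nabla v_j|^2dz\rightharpoonup|\nabla v|^2dz$, and the convergence is strong.
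\end{proof}

\begin{corollary}[local compactness]\label{compact}
The following hold up to subsequences, with convergence in $C^0_{loc}\cap W^{1,2}_{loc}(B_1)$.
\begin{enumerate}[label=\upshape(\roman*)]
\item Let $u_j$ be almost critical on tame discs $B_1$, with $\nu_j(B_1)\le\eta_0/2$ and $\epsilon_j+\beta_j(B_1)\to0$. Then $u_j$ converges to an $F$-minimal map. If the limit is nonconstant, then $a_j\to0$ uniformly.
\item Let $u_j$ be $F$-minimal on $B_1$ and $s_j\to0$. If $v_j:=s_j^{-1}(u_j-u_j(0))$ has bounded Dirichlet energy, then $v_j$ converges to a frozen solution.
\end{enumerate}
\end{corollary}

\begin{proof}[Proof of Corollary \ref{compact}]
In both cases Lemma \ref{holder} gives locally uniform convergence. In (i), if $a_j\ge c>0$ along a subsequence, then $\nabla u_j\to0$ in $L^4$ and we are done. Otherwise $a_j\to0$, and almost criticality together with \eqref{structure} gives \eqref{divcurl} for $p_j=v_j=u_j$. In (ii), \eqref{divcurl} holds with $p_j=u_j$, by \eqref{el} divided by $s_j$. We apply Lemma \ref{strong} on smaller discs. Conformality and the equation pass to the strong limit.
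\end{proof}

On a cylinder $I\times S^1$, with $S^1=\R/2\pi\Z$, we abbreviate $\nu([s,t]\times S^1)$ to $\nu[s,t]$, and similarly for $\beta$.

\begin{lemma}[no energy in necks]\label{neck}
There are an integer $L$ and $\eta_1\in(0,\eta_0)$ with the following property. Let $u$ be almost critical and let $[0,n]\times S^1$ be a conformal cylinder in $\Sigma$, with $n\ge2L$. Assume that all unit discs centered on it are tame and have $\nu+\epsilon\le\eta_1$. Then
\[ \nu[0,n]\le C\big(\nu[0,L]+\nu[n-L,n]+\beta[0,n]+\epsilon\big). \]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{neck}]
For a unit vector $d\in\R^q$, let $\Lambda_d$ be the orthogonal projection onto $d^\perp$. There are $c,\delta_1>0$ such that
\begin{equation}\label{rankone}
\Big|\Lambda_d\int\B\,d\mu\Big|+\Big|\int\tau\,d\mu\Big|\ge c\int d\mu
\end{equation}
for every $d$ and every finite positive measure $\mu$ on the oriented planes based in a set of diameter at most $\delta_1$. Otherwise, by compactness, the left-hand side would vanish for a probability measure on some $\Gr_p$. Then $\int\B\,d\mu$ has rank at most one, so (H) applies with two different planes $E$, which is absurd.

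Consider $Q:=[i,i+L]\times S^1$ and let $Q'$ be the union of its first and last unit segments. By Lemma \ref{holder}, $\osc_Qu\le\delta_1$ if $\eta_1$ is small in terms of $L$ and $\delta_1$. Let $\chi(t)$ be a cutoff on $Q$, equal to $1$ outside $Q'$. Let $\bar u_\pm$ be the means of $u$ on the two components of $Q'$, and choose $d$ with $\bar u_+-\bar u_-\in\R d$. Set
\[ \mathbf B:=\int_Q\chi\,P\,T(u,P),\qquad\mathbf t:=\int_Q\chi\,P_1\wedge P_2. \]
Integration by parts and Poincar\'e's inequality on circles give $|\int\chi\,\de_1u\wedge\de_2u|\le C\nu(Q')$. Hence $|\mathbf t|\le C\nu(Q')+C\sqrt{\nu(Q)\beta(Q)}$.

Choose a matrix $\Lambda$ with $|\Lambda|\le1$, $\Lambda d=0$ and $\tr(\Lambda\mathbf B)=|\Lambda_d\mathbf B|$. We test with
\[ w_i:=\chi\Lambda(u-\bar u_-)=\chi\Lambda(u-\bar u_+). \]
Poincar\'e's inequality applies at both ends, so $\int|\nabla w_i|^2\le C\nu(Q)$ and $\int a|\nabla w_i|^4\le C\beta(Q)$. By \eqref{structure},
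\[ d\E(u)[w_i]\ge|\Lambda_d\mathbf B|-C\big(\nu(Q')+\sqrt{\nu(Q)\beta(Q)}+\beta(Q)+\delta_1\nu(Q)\big). \]
Using \eqref{rankone} and decreasing $\delta_1$, we obtain
\[ d\E(u)[w_i]\ge c\,\nu(Q)-C\nu(Q')-C\beta(Q), \]
with constants independent of $L$. We sum over the integers $0\le i\le n-L$. Since $\|\sum_iw_i\|\le C_L(1+\nu[0,n])$, this gives
\[ cL\,\nu[L,n-L]\le2C\nu[0,n]+CL\,\beta[0,n]+C_L\epsilon(1+\nu[0,n]). \]
It remains to fix $L\ge4C/c$ and then $\eta_1$ small.
\end{proof}

\section{Multiplicity one in the limit}\label{multsec}

We use the Deligne--Mumford compactness theorem, in the form given by plumbing coordinates (see \cite{acg}). Consider a sequence of complex structures on $\Sigma$, each with the same number (at least three) of distinct marked points. Up to subsequences, there are a closed Riemann surface $S$, possibly disconnected and of total genus at most $\operatorname{genus}(\Sigma)$, and a finite set $Z\subset S$ with disjoint coordinate discs around its points, such that the following holds. Write $S_\rho$ for the complement of the coordinate discs of radius $\rho$.
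\begin{itemize}
\item There are $\rho_j\to0$ and embeddings $\psi_j:S_{\rho_j}\to\Sigma$, avoiding the marked points and holomorphic in the coordinate discs, such that the pulled back complex structures converge smoothly on $S\setminus Z$ to that of $S$.
\item For fixed small $\rho$, the complement of $\psi_j(S_\rho)$ and of the marked points is a union of conformal cylinders $I\times S^1$, of diverging or infinite length. Near each boundary circle, the cylinder coordinates are the logarithmic polar coordinates around a point of $Z$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u_j$ be given by Proposition \ref{sequence}. The measures $\nu_j$ have no atoms and have bounded mass.

\emph{Step 1: marked points.} Fix a small $\eta_2>0$ and call a $g_j$-ball \emph{heavy} if it has $\nu_j$-measure at least $\eta_2$. We select disjoint heavy balls one after the other, each with radius at most twice the infimum of the radii still available. The process stops after a bounded number of steps. Every heavy ball, once enlarged five times, contains a selected one. We mark two points in each selected ball and three further points, which on the sphere we take equally spaced on a great circle. Up to subsequences the number of marked points is constant.

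We claim that, if $\phi:B_2\to\Sigma$ is injective, holomorphic and avoids the marked points, then $\phi(B_1)$ is tame and has measure at most $\eta_1/2$. Given $z\in B_{3/2}$, lift $\phi$ to the model surface of constant curvature, normalized by an isometry so that $\phi(z)=0$. Then $|\nabla\lambda(z)|=|\phi''(z)/\phi'(z)|$, which is bounded by a universal constant $\Gamma$ by Koebe's distortion theorem. In the spherical case we use here that $\phi$ has no pole within a definite distance from $z$, by Montel's theorem. It follows that $\phi(B_1)$ is covered by a bounded number of $g_j$-balls whose fivefold enlargements lie in $\phi(B_2)$. None of them is heavy, so $\nu_j(\phi(B_1))\le C\eta_2\le\eta_1/2$.

\emph{Step 2: convergence.} Let $S$, $Z$, $\psi_j$ be as above. We apply Corollary \ref{compact} in isothermal coordinates for $\psi_j^*g_j$, which can be chosen to converge smoothly. A subsequence of $u_j\circ\psi_j$ converges in $C^0_{loc}\cap W^{1,2}_{loc}(S\setminus Z)$ to an $F$-minimal map $\Phi$ of finite energy. By Step 1, Lemma \ref{neck} applies to each cylinder, letting $n\to\infty$ for the half-infinite ones. Since $\beta_j(\Sigma)\to0$, it gives
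\begin{equation}\label{noloss}
\limsup_{j\to\infty}\nu_j(\Sigma\setminus\psi_j(S_\rho))\le C\int_{S\setminus S_\rho}|d\Phi|^2,
\end{equation}
and the right-hand side tends to $0$ with $\rho$.

View a punctured neighborhood of a point of $Z$ as a half-cylinder, and let $\Theta(t)$ be the energy of $\Phi$ on $[t,\infty)\times S^1$. For large $t$, Lemma \ref{neck} gives $\Theta(t)\le C(\Theta(t)-\Theta(t+L))$, so $\Theta$ decays exponentially. By Lemma \ref{holder}, $\Phi$ extends to a H\"older continuous map on $S$. Equation \eqref{el} holds across $Z$, since points have zero capacity.

As $G=f$ on conformal maps, strong convergence and \eqref{noloss} give $\F(\Phi)=\lim_j\E_j(u_j)=W$. Together with property (4) of Proposition \ref{sequence}, they also give (iv). We discard the components on which $\Phi$ is constant. This proves (i), (ii) and (iv).

\emph{Step 3: the index.} Suppose that there is a linear map $\xi\mapsto w_\xi\in C_c^\infty(\reg(\Phi),\R^q)$ on $\R^{k+1}$ with
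\[ \delta^2\F(w_\xi):=\frac{d^2}{dt^2}\F(\Pi(\Phi+tw_\xi))\Big|_{t=0}<0\qquad\text{for }\xi\ne0. \]
Using logarithmic cutoffs, we can assume that the supports avoid $Z$. On these supports $a_j\to0$, by Corollary \ref{compact}. After multiplying by a constant, we thus have $\|w_\xi\circ\psi_j^{-1}\|_j\le|\xi|$. Property (3) provides $v_j$ and $\xi_j\ne0$, and we can assume that $\xi_j/|\xi_j|\to\xi$.

On the supports, $(u_j+v_j)\circ\psi_j\to\Phi$ uniformly and in $W^{1,2}$, and we can assume that the gradients converge a.e. Divide the inequality in (3) by $|\xi_j|^2$, and view its left-hand side as the integral of a pointwise Taylor remainder. The contributions of $G$ and $D$ are bounded by $C(1+|\nabla(u_j+v_j)|^2)$, which is equi-integrable. Since $G=f$ near nonzero conformal maps and $\kappa_j\to0$, their total converges to $\frac12\delta^2\F(w_\xi)$. The contribution of the quartic term is bounded by $Ca_j(1+|\nabla(u_j+v_j)|^4)$, whose integral tends to $0$. Hence $\delta^2\F(w_\xi)\ge0$, a contradiction.
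\end{proof}

\section{Regularity of the limit}\label{regsec}

In this section $F$ satisfies (UH). We begin with the inequality which replaces convexity.

\begin{lemma}[monotonicity at one point]\label{onepoint}
For each $P^0\in\cone_p\setminus\{0\}$ there are a matrix $\Lambda'$ and a $2$-form $\omega'$, of norm at most $C$, such that for all $P\in\cone_p$, with $H:=P-P^0$,
\begin{equation}\label{coercive}
\tr\big((T(P)-T(P^0))\Lambda'H\big)+\omega'(H_1\wedge H_2)\ge|H|^2.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{onepoint}]
Let $E$ be the image of $P^0$, let $\Lambda,\omega$ be given by (UH), and set
\[ N(P):=\tr(\Lambda P\,T(P))+\omega(P_1\wedge P_2). \]
Then $N\ge0$ on all injective maps into $T_p\M$, and $N(P)\ge c\dist(P,\cone_E)^2$ on $\cone_p$. Since $N(P^0)=0$, we also have $dN(P^0)=0$. As $\Lambda P^0=0$, this gives
\[ N(P)=N(P)-dN(P^0)[H]=\tr\big((T(P)-T(P^0))\Lambda H\big)+\omega(H_1\wedge H_2). \]
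Next, with $\omega_E$ the area form of $E$, the quantity
\[ \tr\big((T(P)-T(P^0))H\big)-2F_{odd}\,\omega_E(H_1\wedge H_2) \]
equals $F_{ev}|H|^2$ for $P\in\cone_E$, by \eqref{planar}. As $T$ is Lipschitz on $\cone_p$, it is at least $c|H|^2-C\dist(P,\cone_E)^2$ for all $P\in\cone_p$. Adding a large multiple of $N$ gives the claim.
\end{proof}

The next proof follows the blow-up scheme of Evans \cite{evans}; compare \cite{dt} for Lipschitz graphs.

\begin{lemma}[regularity at points of small excess]\label{epsreg}
Let $u$ be $F$-minimal on $B_r(z)$ and assume that the mean $Q$ of $\nabla u$ is nonzero. If
\[ \mathbf e(z,r):=|Q|^{-2}\media_{B_r(z)}|\nabla u-Q|^2+(r|Q|)^{1/2} \]
is small enough, then $u$ is a smooth immersion on $B_{r/2}(z)$. Moreover, $(r|Q|)^{-1}(u(z+r\cdot)-u(z))$ satisfies uniform bounds in each $C^l(B_{1/2})$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{epsreg}]
We claim that, for a fixed $\theta\in(0,\frac18)$, we have $\mathbf e(z,\theta r)\le\frac12\mathbf e(z,r)$ whenever $\mathbf e(z,r)$ is small. Consider a sequence $u_n$ on $B_1$ with $\mathbf e(0,1)=\delta_n^2\to0$. Set $s_n:=|Q_n|\le\delta_n^4$, $p_n:=u_n(0)$ and $v_n:=s_n^{-1}(u_n-p_n)$. By Lemma \ref{holder}, $v_n$ is bounded on $B_{1/2}$. There we have $\nabla v_n=P_n+O(s_n|\nabla v_n|)$ with $P_n(z)\in\cone_{p_n}$, and
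\[ \Big|\int\tr(T(p_n,P_n)\nabla w)\Big|\le Cs_n(\|\nabla w\|_{L^2}+\|w\|_{L^\infty}). \]
Let $\ell$ be an affine map with bounded coefficients and gradient $P^0\in\cone_{p_n}\setminus\{0\}$. We test with $\chi^2\Lambda'(v_n-\ell)$, use \eqref{coercive}, and integrate the term with $\omega'$ by parts. This gives
\begin{equation}\label{cacc}
\int_{B_\theta}|\nabla v_n-P^0|^2\le C\theta^{-2}\int_{B_{2\theta}}|v_n-\ell|^2+C_\theta s_n.
\end{equation}

Choose $P_n^0\in\cone_{p_n}$ within $C\delta_n$ of $Q_n/s_n$. Up to subsequences $p_n\to p$, $P_n^0\to P^0$, and $\delta_n^{-1}(v_n-P_n^0z-c_n)\rightharpoonup y$ in $W^{1,2}(B_{1/2})$, for suitable constants $c_n$. The cone and the map $T$ are smooth near $P^0$, so the errors made by linearizing them are $O(\delta_n^2)$ in $L^1$. Thus $\nabla y$ takes values in the tangent space to $\cone_p$ at $P^0$, and $\operatorname{div}(dT(P^0)[\nabla y])=0$. The linearization of \eqref{coercive} gives a Caccioppoli inequality for this system with constant coefficients. Applying it to the derivatives of mollifications of $y$, we get $|\nabla^2y|\le C$ on $B_{1/4}$.

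There are elements of $\cone_{p_n}$ of the form $P_n^0+\delta_n\nabla y(0)+o(\delta_n)$. Using them in \eqref{cacc}, together with the strong $L^2$ convergence to $y$, we obtain
\[ \mathbf e(0,\theta)\le(C\theta^2+\theta^{1/2}+o(1))\delta_n^2. \]
This proves the claim.

Iterating at nearby centers, Campanato's criterion shows that $u$ is a $C^{1,\alpha'}$ immersion on $B_{3r/4}(z)$ for some $\alpha'>0$, with scale invariant bounds. Its image is locally a graph solving the nonparametric Euler--Lagrange system. This system is elliptic, by the linearization of \eqref{coercive} in normal directions of rank one. Schauder theory gives the smoothness of the graph, and then of its conformal parametrization, with estimates.
\end{proof}

Lemma \ref{epsreg} applies at every $L^2$-Lebesgue point where $\nabla u\ne0$, which proves the first assertion of Theorem \ref{regthm}. It also has the following consequence.
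\begin{itemize}[leftmargin=25pt]
\item[$(*)$] In Corollary \ref{compact}(ii), suppose that the limit $v$ is $C^1$ near $z$ and $\nabla v(z)\ne0$. Then, on a fixed neighborhood of $z$, the maps $v_j$ are eventually smooth immersions and converge smoothly.
\end{itemize}

\begin{lemma}[frozen solutions are $C^1$]\label{frozen}
In cases {\upshape(a)} and {\upshape(b)}, every frozen solution $v$ on a disc is $C^1$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{frozen}]
In case (b), difference quotients and \eqref{monotone} give $v\in W^{2,2}_{loc}$, with $\int_{B_r}|\nabla^2v|^2\le C\int_{B_{2r}\setminus B_r}|\nabla^2v|^2$ on all concentric discs. By hole filling and Morrey's lemma, $\nabla v$ is H\"older continuous.

In case (a) we count the critical points of height functions, an idea which goes back to Rad\'o. We refer to \cite{aim} for the standard facts on planar quasiregular maps. We can assume that the image of $v$ is not contained in a plane, since otherwise $v$ is harmonic.

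For a unit vector $e$, let $E:=e^\perp$ and $h_e:=e\cdot v$. The form $\omega$ in \eqref{choice} vanishes on $E$, so it equals $e\wedge e'$ for a unique $e'\in E$. The function $N$ from the proof of Lemma \ref{onepoint} therefore factors as
\[ N(P)=V_e(P)\cdot P^*e,\qquad V_e(P):=T(P)(\xi_+-\xi_-)+(e'\cdot P_2,\,-e'\cdot P_1). \]
Since $dN=0$ on $\cone_E\setminus\{0\}$, the Lipschitz map $V_e$ vanishes on $\cone_E$. Also, $\dist(P,\cone_E)$ is comparable to $|P^*e|$ on $\cone_p$. So the divergence-free field $V:=V_e(\nabla v)$ satisfies
\[ |V|\le C|\nabla h_e|,\qquad V\cdot\nabla h_e\ge c|\nabla h_e|^2. \]
Taking a stream function of $V$ as imaginary part, $h_e$ is the real part of a quasiregular map $w_e$. The distortion is uniformly bounded and $|\nabla w_e|\le C|\nabla h_e|$.

The maps $w_e$ are nonconstant and, once normalized at a point, depend continuously on $e\in S^2$. By the Sto\"ilow factorization, the compactness of normalized quasiconformal maps and Hurwitz's theorem, the number of branch points of $w_e$ in a given compact set is bounded independently of $e$. At a point of $\reg(v)$ with normal $e$ and $K\ne0$, the function $h_e$ has a nondegenerate critical point, so $w_e$ branches there. The area formula for the Gauss map and \eqref{saddle} then give
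\begin{equation}\label{total}
\int_{\reg(v)\cap B'}|A|^2\,d\operatorname{vol}_{g_v}<\infty\qquad\text{for every compact set }B'.
\end{equation}

Let $e_1,e_2,e_3$ be an orthonormal basis, and let $z_0$ be a point where none of the $w_{e_i}$ branches. These maps are quasiconformal near $z_0$, so $|\nabla v|^2dz$ is doubling there. Consider the rescalings of $v(z_0+r\cdot)-v(z_0)$ with unit energy on $B_1$. Along a sequence $r\to0$, they converge on $B_2$ to a nonconstant frozen solution $v'$. By $(*)$ and \eqref{total}, $A=0$ on the nonempty set $\reg(v')$. So a height function of $v'$ is constant on an open set, hence everywhere, by quasiregularity. Thus $v'$ is planar and harmonic.

Some $e_i\cdot v'$ is nonconstant. It is the real part of a nonconstant limit of quasiconformal maps, which is injective. Its level sets are thus locally arcs and, being harmonic, it has no critical points. Hence $\nabla v'(0)\ne0$, and $z_0\in\reg(v)$ by $(*)$.

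We have shown that the complement of $\reg(v)$ is discrete. By \cite[Theorem~3.1]{kl}, a conformal immersion of a punctured disc with finite area and $\int|A|^2<\infty$ is $W^{2,2}$ across the puncture $z_0$, with $|\nabla v|$ comparable to $|z-z_0|^n$ for an integer $n\ge0$. If $n\ge1$, then $\nabla v$ is continuous at $z_0$. If $n=0$, then $\mathbf e(z_0,r)\to0$ by Poincar\'e's inequality, and Lemma \ref{epsreg} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{regthm}]
In view of Lemmas \ref{classes} and \ref{epsreg}, only the last assertion remains. Let $u$ be $F$-minimal on a coordinate disc and write $m(z,r):=\media_{B_r(z)}|\nabla u|^2$. We claim that there is $C_0$ such that, whenever $r^2m(z,r)\le C_0^{-1}$, one of the following holds:
\begin{itemize}
\item $z\in\reg(u)$ and $|\nabla u(z)|^2\le C_0\,m(z,r)$;
\item $m(z,r')\le\frac12m(z,r)$ for some $r'\in[r/C_0,r/2]$.
\end{itemize}
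Otherwise, take counterexamples with $C_0\to\infty$ and rescale them to have unit energy on $B_1$. They subconverge to a frozen solution $v$, which is $C^1$ by Lemma \ref{frozen}. If $\nabla v(0)\ne0$, the first alternative eventually holds by $(*)$. If $\nabla v(0)=0$, the second one does, by strong convergence. This proves the claim.

We iterate the claim. If $z\notin\reg(u)$, we get $m(z,r)\to0$ as $r\to0$. If $z\in\reg(u)$, we get $|\nabla u(z)|^2\le C_0m(z,r)$ for all $r$ below a locally uniform threshold. Thus $\nabla u$, extended by zero outside $\reg(u)$, is continuous. So $u$ is $C^1$ and $\reg(u)=\{\nabla u\ne0\}$.

On $\reg(u)$, \eqref{saddle} gives locally
\[ \Delta\log|\nabla u|=-\tfrac12K|\nabla u|^2\ge c|A|^2|\nabla u|^2-C', \]
with $C'$ depending on $u$. The function $\log|\nabla u|+C'|z|^2$ tends to $-\infty$ at the remaining points, so it is subharmonic. On a connected surface where the map is nonconstant, it cannot be identically $-\infty$ on a disc. Its Riesz measure is then locally finite, and in particular $\int|A|^2\,d\operatorname{vol}<\infty$.

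Let $z_0\notin\reg(u)$, let $2\pi n$ be the mass of the Riesz measure at $z_0$, and set
\[ v_r:=\frac{u(z_0+r\cdot)-u(z_0)}{r\max_{\overline B_r(z_0)}|\nabla u|}. \]
By the classical description of the blow-ups of planar subharmonic functions, $\log|\nabla v_r|\to n\log|z|$ in $L^1_{loc}$. So $v_r$ subconverges on $B_1$ to a frozen solution $v$ with $|\nabla v|=|z|^n$. Its induced metric is flat, hence $A=0$ on $B_1\setminus\{0\}$ by \eqref{saddle}. Thus $v$ is planar, harmonic and conformal, and $n$ is an integer. By $(*)$, $n\ne0$. Each point outside $\reg(u)$ therefore carries a mass of at least $2\pi$, and there are finitely many such points.
\end{proof}

\appendix
\section*{Appendix.}
\renewcommand{\thesection}{A}
\setcounter{definition}{0}
\setcounter{equation}{0}

The first example shows that Corollary \ref{compact} needs more than ellipticity. It uses three resonant frequencies, as in \v Sver\'ak's example \cite{sverak}. Jakimiuk, Kolasi\'nski and Le\'sniak \cite{jkl} showed that Euclidean norms on $2$-vectors can violate the atomic condition.

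\begin{prop}[ellipticity does not give strong convergence]\label{counter}
On the flat torus $\R^8/2\pi\Z^8$ there are an even elliptic integrand $F$ and smooth $F$-minimal immersions of a torus, all inducing the same metric, which converge uniformly but not strongly in $W^{1,2}$ on any open set.
\end{prop}

\begin{proof}[Proof of Proposition \ref{counter}]
Use coordinates $(x,z)\in\R^2\times\C^3$ and let $\theta_1:=x_1$, $\theta_2:=x_2$, $\theta_3:=-x_1-x_2$. With indices modulo $3$, we have $d\theta_l\wedge d\theta_{l+1}=dx_1\wedge dx_2$. Set $\alpha_l:=d\bar z_l\wedge d\theta_{l+1}-dz_{l+1}\wedge dz_{l+2}$ and, for $\eta>0$,
\[ F(\tau)^2:=|dx_1\wedge dx_2(\tau)|^2+\sum_l|\alpha_l(\tau)|^2+\eta|\tau|^2. \]
This is a Euclidean norm on $\Lambda_2\R^8$, hence elliptic. It is invariant under the maps $(x,z_l)\mapsto(x+y,e^{i\theta_l(y)}z_l)$, for $y\in\R^2$. The invariant graphs are $z_l=-ir_le^{i\theta_l(x)}$, with $r\in\C^3$. On them $f$ is the constant
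\[ \Big(1+\sum_l|\bar r_l-r_{l+1}r_{l+2}|^2+\eta\,\mathsf p(r)\Big)^{1/2}, \]
where $\mathsf p$ is a polynomial in $r,\bar r$. The sum vanishes exactly at $r=0$ and on the compact set $\{|r_l|=1,\ r_1r_2r_3=1\}$. So for small $\eta$ there is a local minimum at some $r\ne0$.

The Euler--Lagrange expression of an invariant graph is itself an invariant variation, so it vanishes for this $r$. Dilating the graph by $1/j$, we get critical immersions of $\R^2/2\pi\Z^2$ which converge uniformly to $x\mapsto(x,0)$. They all induce the metric $|dx|^2+\sum_l|r_l|^2d\theta_l^2$, while the limit induces $|dx|^2$.
\end{proof}

\begin{prop}[no lower bound for index plus nullity]\label{lower}
Let $\Sigma=\R^2/\Z^2$, $\M=\R^3/\Z^3$ and $F\equiv1$. For every $k$ there is a nonzero class in $H_k(\Imm(\Sigma,\M);\Z_2)$ of width $1$. Every branched minimal immersion with total genus at most one and area $1$ has index $0$ and nullity $1$, the nullity being that of the normal Jacobi operator.
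\end{prop}

\begin{proof}[Proof of Proposition \ref{lower}]
The space of contractible loops of injective $3\times2$ matrices is homotopy equivalent to $SO(3)\times\Omega S^3$. So it has nonzero mod $2$ homology in every degree. Choose a family of loops $(\gamma_x)_{x\in X}$, on a finite $k$-dimensional complex, carrying a nonzero class of degree $k$. Let $\iota:\Sigma\to\M$ be a coordinate torus. By the Smale--Hirsch theorem (see \cite{gromov}), the family of formal immersions $z\mapsto(\iota(z),\gamma_x(z_1))$ is homotopic to a family of immersions $\Phi_x$. This family carries a nonzero class, as we see by restricting $d\Phi_x$ to the circle $\{z_2=0\}$.

As a family of maps, $\Phi$ is homotopic to the constant family $\iota$. By Lemma \ref{hprinc}, the width of the class is at most $\operatorname{area}(\iota)=1$. It is at least $1$, since $\iota$ is calibrated. Finally, harmonic maps from spheres to $\M$ are constant and those from tori are affine. So a branched minimal immersion as in the statement is a single flat torus, whose Jacobi operator is the Laplacian on functions.
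\end{proof}

\end{document}
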